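\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prob}[thm]{Problem}
\newtheorem{quest}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}

\title[Complemented subspaces of separable duals]{A complemented subspace of a separable dual need not be a dual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Call a Banach space a dual if it is isomorphic to the dual of some Banach space.
We prove that a complemented subspace of a separable dual need not be a dual. In particular, a
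separable space with the Radon--Nikod\'ym property may be complemented in its bidual without being a
dual. The example is not a dual although its square is a separable dual. It comes from two
James--Lindenstrauss constructions, combined with Ferenczi's method of matrix symbols for operators
between powers of subspaces of a Gowers--Maurey space.

We also obtain, for each $k$, a space whose $n$-th power is a dual exactly when $n\geq k$, and a
complex space which is a dual as a real space but not as a complex one.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The scalar field $\K$ is $\R$ or $\C$. We say that a Banach space {\em is a dual} if it is
isomorphic to $V^*$ for some Banach space $V$ over $\K$. Further terminology is collected at the end
of this section.

Every dual is complemented in its bidual (Dixmier \cite{D}), and the latter property is inherited by
complemented subspaces. The property of being a dual is not inherited. Indeed $L_1$ is complemented in
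$C[0,1]^*$, but it fails the Radon--Nikod\'ym property (RNP), which all separable duals have,
see \cite{DU}. This obstruction disappears when the ambient dual is separable, and one is left with
the following questions.

\begin{prob}\label{p1} Is every complemented subspace of a separable dual itself a dual?
\end{prob}

\begin{prob}\label{p2} More generally, must a separable space with the RNP which is complemented
in its bidual be a dual?
\end{prob}

We regard these questions as folklore: we do not know who asked them first, and we know of no earlier
answer. Several results point in the positive direction. Quasi-reflexive spaces are duals
(Civin--Yood \cite{CY}). More generally, if $X$ is complemented in $X^{**}$ and $X^{**}/X$ is reflexive,
then $X$ is a dual, since a reflexive complement is weak$^*$ closed. Separable Banach lattices with the
RNP are duals by a theorem of Talagrand \cite{T}. The separable spaces with the RNP of
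Bourgain--Delbaen \cite{BD} and McCartney--O'Brien \cite{MO} which are not duals do not even embed
into a separable dual, so they have no bearing on Problem \ref{p1}.

The closest earlier construction known to us is due to Cabello S\'anchez and Castillo \cite{CC}. To
solve the three-space problem for duals, they built an extension of a separable dual by $\ell_2$ which
is not a dual. We also destroy the preduals of a space by twisting it with a reflexive space. The
difficulty here is to do so while keeping the space complemented in its bidual.

We answer both problems negatively, with a space which is one half of a separable dual.

\begin{thm}\label{t1} Over $\R$ and over $\C$, there is a Banach space $X$, with separable duals of
all orders, such that $X$ is not a dual and $X\oplus X$ is a dual.
\end{thm}

Our treatment of powers follows Ferenczi's solution \cite{F} of Pietsch's problem on proper
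operator ideals. To decide whether the Gowers--Maurey shift space embeds into a power of one of its
subspaces, he replaces operators between powers by matrices of symbols. A vector in the kernel of such a
matrix yields vectors on which the operator is small, so that a question about embeddings becomes a
question about a determinant (\cite{F}, Section 5).

We make the existence of a predual depend on a determinant in the same way. Starting from
subspaces $A$ and $B$ of a power of the Gowers--Maurey space, we build a space $X$ which is complemented
in $X^{**}$. Any predual of $X^n$ produces an operator from $A^n$ to $B^n$ with invertible symbol, and
conversely any invertible symbol produces a predual. The symbols of operators from $A$ to $B$ can be
made to fill any given linear space of square matrices. This leads to the following statement, where
$M_n(\cS)$ is the set of $nm\times nm$ matrices whose $n^2$ blocks of size $m\times m$ all belong to $\cS$.

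\begin{thm}\label{t2} Let $\cS$ be a linear subspace of $M_m(\K)$. There is a Banach space $X$ over
$\K$, complemented in $X^{**}$ and with separable duals of all orders, such that for every $n\geq1$
$$X^n \text{ is a dual}\iff M_n(\cS)\text{ contains an invertible matrix.}$$
\end{thm}

Theorem \ref{t1} corresponds to the skew-symmetric $3\times3$ matrices. These are all singular, but
they may be assembled into an invertible $6\times6$ matrix; this is the standard example
separating commutative from noncommutative rank, see \cite{FR, DM}. Other choices of $\cS$ delay the
appearance of a predual as long as one wishes.

\begin{thm}\label{t3} For each $k\in\{2,3,\dots,\infty\}$ there is a complemented subspace $X$ of a
separable dual, real or complex, such that $X^n$ is a dual if and only if $n\geq k$.
\end{thm}

Finally, being a dual turns out to be sensitive to the field of scalars.

\begin{thm}\label{t4} There is a separable complex Banach space which is a dual as a real space, but
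not as a complex space.
\end{thm}

\subsection{Background and definitions}

Operators are bounded and linear, subspaces are closed, and $X$ is identified with its canonical image
in $X^{**}$. An operator from $X$ to $Y$ and the operator it induces coordinatewise from $X^n$ to $Y^n$
are denoted by the same letter. We refer to \cite{LT} for finite dimensional decompositions (FDD), in
which we allow zero summands. A {\em block} is a finitely supported vector, and its {\em range} is the
smallest interval containing its support. Blocks are {\em successive} if their ranges are in increasing order
and disjoint. An FDD is {\em bimonotone} if the projections onto intervals of coordinates have norm at most $1$.

We put $\theta(N)=\log_2(N+1)$. An FDD has a {\em lower $\theta$-estimate} if
$\sum_{j\leq N}\|x_j\|\leq\theta(N)\|\sum_{j\leq N}x_j\|$ for all successive blocks $x_1,\dots,x_N$.
If the FDD is also bimonotone, then successive blocks $x_j^*$ of the dual decomposition satisfy
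\begin{equation}\label{upper}
\|x_1^*+\dots+x_N^*\|\leq\theta(N)\max_j\|x_j^*\|.
\end{equation}

Duals will be recognized by Dixmier's criterion \cite{D}.

\begin{lemma}\label{dix} A Banach space $X$ is a dual if and only if $X^{**}=X\oplus\cN$ for some
weak$^*$ closed subspace $\cN$.
\end{lemma}

\begin{proof} The condition is invariant under isomorphism, and for $X=V^*$ it holds with
$\cN=V^\perp\subset V^{***}$. Conversely it gives $X\simeq X^{**}/\cN=(\cN_\perp)^*$.
\end{proof}

The only deep result we need concerns the space of Gowers and Maurey \cite{GM}, in the form given in \cite{GM2}.

\begin{thm}[Gowers--Maurey]\label{gm} Over $\R$ and over $\C$ there is a reflexive space $G$ with a
normalized bimonotone basis $(g_t)$ satisfying a lower $\theta$-estimate, and with the following
property. If $\Gamma\subset\N$ is infinite and $T:[g_t]_{t\in\Gamma}\to G$ is an operator, then there is
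a scalar $\lambda$ such that $\|Tg_t-\lambda g_t\|\to0$ as $t\to\infty$ in $\Gamma$.
\end{thm}

This is \cite{GM2}, Theorem 5 and (4.1), for the set of spreads reduced to the identity. It is shown
there that, for some $\lambda$, $\|Tx_j-\lambda x_j\|\to0$ whenever $(x_j)$ are successive blocks in the
domain with $\|x_j\|_{(j)}\leq1$. Here $\|x\|_{(j)}$ is the largest sum of the norms of $j$ successive
pieces of $x$, which equals $1$ when $x$ is a basis vector.

\section{Sums of James--Lindenstrauss type}

The construction below goes back to James \cite{J} and Lindenstrauss \cite{L}, see also Bellenot
\cite{Be}. In those papers the summands usually exhaust the ambient space over and over. We need a version
in which this happens only for a subspace, so we include the proofs.

\subsection{Definition and estimates}

Let $E$ be a Banach space, $(E_t)_{t\geq1}$ a sequence of finite dimensional subspaces of $E$, and $1<r<\infty$.

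\begin{defin} We denote by $D=J_r(E_t)$ the Banach space of sequences $d=(d_t)\in\prod_tE_t$ for which
$$\|d\|=\sup\Big(\sum_j\Big\|\sum_{t\in I_j}d_t\Big\|^r\Big)^{1/r}<\infty,$$
the supremum being over finite families of disjoint finite intervals $I_j$. We denote by
$Z=J_r(E_t)_*$ the norm closure in $D^*$ of the functionals which depend on finitely many coordinates.
\end{defin}

For $e\in E_t$ let $[e]_t$ be the sequence equal to $e$ in place $t$ and to $0$ elsewhere; its norm
is $\|e\|$. Restriction to an interval is contractive on $D$, and restrictions $d^j$ of $d$ to disjoint
intervals satisfy $\sum_j\|d^j\|^r\leq\|d\|^r$. Since the norms of the initial segments of $d$ increase
to $\|d\|$, it follows that the tails of $d$ tend to $0$. Thus $(E_t)$ is a bimonotone, boundedly complete
FDD of $D$. Consequently $D=Z^*$ and $(E_t^*)$ is a shrinking FDD of $Z$. By H\"older's inequality,
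successive blocks $z_j$ of $Z$ satisfy
\begin{equation}\label{upperZ}
\Big\|\sum_jz_j\Big\|\leq\Big(\sum_j\|z_j\|^{r'}\Big)^{1/r'},\qquad \frac1r+\frac1{r'}=1.
\end{equation}
The {\em sum map} $q:D\to E$, $qd=\sum_td_t$, is well defined and has norm at most $1$.

\begin{lemma}\label{est} Let $d^1,\dots,d^N$ be successive blocks of $D$ with $\|d^j\|\leq\alpha$ and
$\|q(d^1+\dots+d^j)\|\leq\beta$ for all $j$. Then $\|d^1+\dots+d^N\|\leq3(\alpha+\beta)N^{1/r}$.
\end{lemma}

\begin{proof} Partition $\N$ into $N$ consecutive intervals, the $j$-th of which supports $d^j$, and
consider a family of disjoint finite intervals. Those contained in one piece of the partition contribute
at most $N\alpha^r$ in total to the $r$-th power of the norm. There are fewer than $N$ others. The sum over
one of them consists of a final part of one block, an initial part of another, and the sum of the whole
blocks in between, so its norm is at most $2\alpha+2\beta$. Hence the $r$-th power of the norm is at most
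$N\alpha^r+N(2\alpha+2\beta)^r$.
\end{proof}

\subsection{The bidual}

\begin{prop}\label{bidual} Let $W$ be a subspace of $E$, and let $W_t\subset E_t\cap W$ be an increasing
sequence of subspaces whose union is dense in $W$. Assume that $q^*(W^\perp)\subset Z$. Then
\begin{enumerate}
\item for $\eta\in E^*$, we have $q^*\eta\in Z$ if and only if $\eta\in W^\perp$;
\item $Z^{**}=Z+q^*(E^*)$.
\end{enumerate}
\end{prop}

\begin{proof} Put $W_\infty=\bigcup_tW_t$. If $q^*\eta\in Z$ and $w\in W_\infty$, then
$\eta(w)=(q^*\eta)([w]_t)$ tends to $0$ as $t\to\infty$. This proves (1).

Let $\varphi\in Z^{**}=D^*$. Fix a free ultrafilter $\mathcal U$ on $\N$, put
$\eta(w)=\lim_{\mathcal U}\varphi([w]_t)$ for $w\in W_\infty$, and extend $\eta$ to an element of $E^*$.
Then $\psi=\varphi-q^*\eta$ satisfies
\begin{equation}\label{small}
\liminf_t|\psi([w]_t)|=0\qquad(w\in W_\infty).
\end{equation}
We show that $\psi\in Z$. Otherwise there are $\varepsilon>0$ and successive blocks $c^i$ in the unit ball
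of $D$ with $\psi(c^i)\geq2\varepsilon$. They tend to $0$ on $Z$, hence on $q^*(W^\perp)$. In other words
$(qc^i+W)_i$ is weakly null in $E/W$.

Given $j\geq 1$, Mazur's theorem provides a convex combination $c$ of the $c^i$, supported as far out as
we like, and $w\in W_\infty$ with $\|qc-w\|\leq2^{-j}$. By \eqref{small} there is $t$ beyond the support of
$c$ with $w\in W_t$ and $|\psi([w]_t)|\leq\varepsilon$. The block $d^j=c-[w]_t$ satisfies
$$\|d^j\|\leq3,\qquad\|qd^j\|\leq2^{-j},\qquad{\rm Re}\,\psi(d^j)\geq\varepsilon,$$
and the $d^j$ may be chosen successive. Lemma \ref{est} now gives $\varepsilon N\leq12\|\psi\|N^{1/r}$ for
all $N$, which is impossible.
\end{proof}

\section{Applications to the construction of biduals}

In this section $C$ is a reflexive space with a bimonotone FDD $(C_t)$ satisfying a lower
$\theta$-estimate. We write $C_t^*$ for the functionals on $C$ which depend only on the $t$-th coordinate.
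A subspace $A$ of $C$ is {\em diagonal} if it is the closed span of subspaces $A_t\subset C_t$. An
operator $u:A\to B$ between diagonal subspaces is {\em diagonal} if $u(A_t)\subset B_t$ for all $t$.

\subsection{A space with a prescribed reflexive complement}

Let $A$ be diagonal, and let $A^*_{\leq t}$ be the space of functionals on $A$ which depend only on the first
$t$ coordinates. These spaces increase and, $A$ being reflexive, their union is dense in $A^*$. We put
$$F_A=J_{3/2}(A^*_{\leq t})_*.$$
Let $q_A:F_A^*\to A^*$ be the sum map, and let $\iota_A=q_A^*:A\to F_A^{**}$.

\begin{prop}\label{FA} The following hold.
\begin{enumerate}
\item The map $(f,a)\mapsto f+\iota_Aa$ is an isomorphism from $F_A\oplus A$ onto $F_A^{**}$.
\item The map $q_A$ is onto, and $(\ker q_A)^\perp=\iota_A(A)$.
\item If $u:A\to B$ is diagonal, there is an operator $\widetilde u:F_A\to F_B$ with
$\widetilde u^{**}\iota_A=\iota_Bu$.
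\end{enumerate}
\end{prop}

\begin{proof} By Proposition \ref{bidual} with $W=E=A^*$, the map in (1) is a continuous bijection. In
particular $q_A^*$ is an isomorphic embedding, which gives (2). For (3), note that $u^*$ sends
$B^*_{\leq t}$ into $A^*_{\leq t}$. So $(x_t)\mapsto(u^*x_t)$ is an operator from $F_B^*$ to $F_A^*$. As it
acts coordinatewise, it is the adjoint of an operator $\widetilde u:F_A\to F_B$. We have
$q_A\widetilde u^*=u^*q_B$, and it remains to take adjoints.
\end{proof}

\subsection{The twisted space}

We next build a space $Y$ which has a copy of $F_A$ as a complement in $Y^{**}$. The weak$^*$ closure of
this complement will meet $Y$, and the way in which it does so is the source of all our results.

Fix a diagonal subspace $A$. Let
$$E=\{(y,x)\in F_A^*\oplus_\infty C^*:\ q_Ay=x|_A\},\qquad\rho(y,x)=y,\qquad\pi(y,x)=x.$$
Since $q_A$ is onto, $\pi$ maps $E$ onto $C^*$. Its kernel is the separable space $W=\ker q_A\times\{0\}$.
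Choose increasing finite dimensional subspaces $W_t$ of $W$ with dense union, and put
$$E_t=W_t+\big\{([x|_A]_t,x):\ x\in C_t^*\big\}.$$
This is a finite dimensional subspace of $E$ with $\pi(E_t)=C_t^*$. We define
$$Y=J_2(E_t)_*,$$
we let $q:Y^*\to E$ be the sum map, and we consider the adjoint operators
$$\sigma=(\rho q)^*:F_A^{**}\to Y^{**},\qquad\delta=(\pi q)^*:C\to Y^{**}.$$

\begin{prop}\label{Y} The following hold.
\begin{enumerate}
\item $\delta(C)\subset Y$, and $\|\delta c\|\geq\|c\|$ whenever $c\in C_t$ for some $t$.
\item $\sigma\iota_Aa=\delta a$ for all $a\in A$.
\item The map $(z,f)\mapsto z+\sigma f$ is an isomorphism from $Y\oplus F_A$ onto $Y^{**}$.
\end{enumerate}
\end{prop}

\begin{proof} (1) If $c\in C_t$, then $(\delta c)(d)=(\pi d_t)(c)$ depends only on the coordinate $d_t$,
so $\delta c\in Y$. By density $\delta(C)\subset Y$. By bimonotonicity, $c\in C_t$ is normed by some
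$x\in C_t^*$ of norm $1$. Then $e=([x|_A]_t,x)\in E_t$ has norm $1$, and $(\delta c)([e]_t)=\|c\|$.

(2) This is the relation $q_A\rho e=(\pi e)|_A$ which defines $E$.

(3) We have $W^\perp=\pi^*(C)$, so $q^*(W^\perp)=\delta(C)\subset Y$ and Proposition \ref{bidual} applies.
By the Hahn--Banach theorem $E^*=\rho^*(F_A^{**})+\pi^*(C)$. Using Proposition \ref{FA}(1) together with
(1) and (2), we get
$$Y^{**}=Y+\sigma(F_A)+\sigma\iota_A(A)+\delta(C)=Y+\sigma(F_A).$$
If $f\in F_A$ and $\sigma f\in Y$, then $\rho^*f$ vanishes on $W$. So $f\in(\ker q_A)^\perp=\iota_A(A)$,
whence $f=0$. The map is therefore a continuous bijection.
\end{proof}

\subsection{Incomparability}

The exponents $3/2$ and $2$ were chosen for the sake of the next result, an analogue of Pitt's theorem.

\begin{prop}\label{compact} Every operator from $F_A$ to $Y$ is compact.
\end{prop}

\begin{proof} We first claim that if $(z_j)$ are successive blocks of $Y$ of norm at least
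$\varepsilon>0$, then there are a subsequence, still denoted $(z_j)$, and $\gamma>0$ such that
\begin{equation}\label{lower}
\|z_1+\dots+z_N\|\geq\gamma\sqrt N/\theta(N)\qquad(N\geq1).
\end{equation}
Choose $c^j$ in the unit ball of $Y^*$, supported in the range of $z_j$, with $z_j(c^j)\geq\varepsilon$.
The functionals $x_j=\pi qc^j$ are successive blocks in the unit ball of $C^*$, so \eqref{upper} applies to
any subsequence of them. By the open mapping theorem there is $\kappa$ with
${\rm dist}(e,W)\leq\kappa\|\pi e\|$ for all $e\in E$.

We select the subsequence inductively, along with integers $t_j$ lying strictly between the ranges of
$z_j$ and $z_{j+1}$ and vectors $w_j\in W_{t_j}$, in such a way that
$$e_j:=\sum_{i\leq j}(qc^i-w_i)\quad\text{satisfies}\quad\|e_j\|\leq(\kappa+1)\theta(j).$$
Put $e_0=0$, and suppose that $z_j$ has just been selected. Since
$\pi(e_{j-1}+qc^j)=x_1+\dots+x_j$, the vector $e_{j-1}+qc^j$ is within $\kappa\theta(j)$ of $W$. So a suitable
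$w_j$ exists in $\bigcup_tW_t$. We take $t_j$ beyond the range of $z_j$ with $w_j\in W_{t_j}$, and then
select $z_{j+1}$ supported beyond $t_j$.

The blocks $d^j=c^j-[w_j]_{t_j}$ are successive, with $z_j(d^j)\geq\varepsilon$ and $z_i(d^j)=0$ for
$i\neq j$. From $w_j=e_{j-1}+qc^j-e_j$ we get $\|d^j\|\leq(2\kappa+4)\theta(N)$ for $j\leq N$. Lemma
\ref{est} gives
$$\|d^1+\dots+d^N\|\leq3(3\kappa+5)\theta(N)\sqrt N,$$
and \eqref{lower} follows by testing $z_1+\dots+z_N$ against this vector.

Now suppose that $S:F_A\to Y$ is not compact. There are $\varepsilon>0$ and normalized successive blocks
$f_j$ of $F_A$ with $\|Sf_j\|\geq2\varepsilon$. They are weakly null, as the FDD is shrinking. Passing to
a subsequence, we find successive blocks $z_j$ of $Y$ with $\sum_j\|Sf_j-z_j\|\leq\varepsilon$, and we may
assume \eqref{lower}. But \eqref{upperZ} holds in $F_A$ with $r'=3$, so that
$$\gamma\sqrt N/\theta(N)\leq\|S\|N^{1/3}+\varepsilon$$
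for all $N$, a contradiction.
\end{proof}

\section{A solution to the problems}

Fix a linear subspace $\cS$ of $M_m(\K)$. Let $H$ be the vector space $M_m(\K)$, on which $\cS$ acts by
left multiplication. With $e_{ij}$ denoting the matrix units, consider the finite subset
$$\cV=\{e_{ij}:\ i,j\leq m\}\cup\{e_{i1}+e_{ij}:\ i\leq m,\ 2\leq j\leq m\}\cup\{I_m\}$$
of $H$. Partition $\N$ into infinite sets $\Gamma_0$ and $\Gamma_v$, $v\in\cV$.

Let $G$ be the space of Theorem \ref{gm}, and let $C=H\otimes G$ be the $\ell_1$-sum of $m^2$ copies of
$G$. It is reflexive, and $C_t=H\otimes g_t$ is a bimonotone FDD with a lower $\theta$-estimate. We define
diagonal subspaces $A$ and $B$ of $C$ by
$$A_t=B_t=C_t\quad(t\in\Gamma_0),\qquad A_t=\K v\otimes g_t,\quad B_t=\cS v\otimes g_t\quad(t\in\Gamma_v).$$
Each $s\in\cS$ acts on $C$ as $s\otimes I_G$, and this restricts to a diagonal operator from $A$ to $B$.
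The next proposition says that, asymptotically along $\Gamma_0$, there are no other operators. We prove it
in Section \ref{symbols}.

\begin{prop}\label{main} Every operator $T:A^n\to B^n$ has a unique {\em symbol} $\Psi(T)\in M_n(\cS)$
such that, for all $h\in H^n$,
$$\|T(h\otimes g_t)-(\Psi(T)h)\otimes g_t\|\to0\qquad(t\to\infty,\ t\in\Gamma_0).$$
The map $\Psi$ is linear and is computed entry by entry.
\end{prop}

Let $Y$ be the twisted space associated to $A\subset C$. The space of Theorem \ref{t2} is
$$X=Y\oplus F_B.$$
By Propositions \ref{FA} and \ref{Y}, the map $(f,b)\mapsto(\sigma f,\iota_Bb)$ is an isomorphism from
$F_A^n\oplus B^n$ onto a complement of $X^n$ in $(X^n)^{**}$. The other closed complements are the graphs
of operators from this one into $X^n$. That is, they are exactly the subspaces
\begin{equation}\label{graph}
\cN=\big\{(\sigma f+S_1f+R_1b,\ \iota_Bb+S_2f+R_2b):\ f\in F_A^n,\ b\in B^n\big\},
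\end{equation}
where $S_1:F_A^n\to Y^n$, $S_2:F_A^n\to F_B^n$, $R_1:B^n\to Y^n$ and $R_2:B^n\to F_B^n$ are operators,
uniquely determined by $\cN$. Given such an $\cN$, we define $T_\cN:A^n\to B^n$ by the condition
\begin{equation}\label{TN}
S_2^{**}\iota_Aa-\iota_BT_\cN a\in F_B^n\qquad(a\in A^n).
\end{equation}

\begin{prop}\label{nec} If $\cN$ is weak$^*$ closed, then $R_1T_\cN-\delta$ is compact on $A^n$, and
$\Psi(T_\cN)$ is invertible.
\end{prop}

\begin{proof} Let $a\in A^n$, and take a bounded net $(f_\alpha)$ in $F_A^n$ converging weak$^*$ to
$\iota_Aa$. The vectors $(\sigma f_\alpha+S_1f_\alpha,S_2f_\alpha)$ belong to $\cN$. Since $\sigma$ is an
adjoint operator and $\sigma\iota_Aa=\delta a$, passing to the limit gives
$$(\delta a+S_1^{**}\iota_Aa,\ S_2^{**}\iota_Aa)\in\cN.$$
Write this vector in the form \eqref{graph}. By Proposition \ref{compact} the operator $S_1$ is compact, so
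$K=S_1^{**}\iota_A$ is a compact operator into $Y^n$. The first coordinate thus lies in $Y^n$, which forces
$f=0$. The second coordinate then forces $b=T_\cN a$. Comparing first coordinates, we obtain
$$\delta a+Ka=R_1T_\cN a,$$
which is the first assertion.

If $\Psi(T_\cN)$ is singular, then $\Psi(T_\cN)h=0$ for some non-zero $h\in H^n$. The vectors
$a_t=h\otimes g_t$, $t\in\Gamma_0$, belong to $A^n$ and are weakly null, so $Ka_t\to0$. By Proposition
\ref{main} also $T_\cN a_t\to0$. Hence $\delta a_t\to0$, against Proposition \ref{Y}(1).
\end{proof}

\begin{prop}\label{suff} If $M_n(\cS)$ contains an invertible matrix, then $X^n$ has a weak$^*$ closed
complement in its bidual.
\end{prop}

\begin{proof} Let $M\in M_n(\cS)$ be invertible. It acts as an automorphism of $C^n$ and maps $A^n$ into
$B^n$. Applying Proposition \ref{FA}(3) to its entries, we get $\widetilde M:F_A^n\to F_B^n$ with
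$\widetilde M^{**}\iota_A=\iota_BM$. Define $\Theta:(F_A^n)^{**}\oplus B^n\to(X^n)^{**}$ by
$$\Theta(\xi,b)=(\sigma\xi+\delta M^{-1}b,\ \widetilde M^{**}\xi+\iota_Bb).$$
This makes sense because $\delta$ is defined on the whole of $C^n$. The subspace
$\cN=\Theta(F_A^n\oplus B^n)$ has the form \eqref{graph}, so it is a closed complement of $X^n$. For
$a\in A^n$ we have
$$\Theta(\iota_Aa,0)=(\delta a,\iota_BMa)=\Theta(0,Ma),$$
so $\cN$ is the whole range of $\Theta$. Since $\sigma$ and $\widetilde M^{**}$ are adjoints and $B$ is
reflexive, $\Theta$ is an adjoint operator. Its range is norm closed, and therefore weak$^*$ closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}] The equivalence follows from Lemma \ref{dix} and Propositions
\ref{nec} and \ref{suff}. We have seen that $X$ is complemented in $X^{**}$, with
$X^{**}\simeq X\oplus F_A\oplus B$. As $F_A^{**}\simeq F_A\oplus A$, every even dual of $X$ is a finite sum
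of copies of the separable spaces $X$, $F_A$, $A$ and $B$. So all duals of $X$ are separable.
\end{proof}

Whatever $\cS$ is, $X$ is complemented in the separable dual $X^{**}$, and in particular has the RNP. Thus
any $\cS$ consisting of singular matrices answers Problems \ref{p1} and \ref{p2} negatively.

\begin{proof}[Proof of Theorem \ref{t1}] Let $\cS$ be the space of skew-symmetric $3\times3$ matrices, all of
which are singular. Up to a permutation of rows and columns, $M_2(\cS)$ contains
$$\begin{pmatrix}0&I_2&-V\\-I_2&0&U\\V&-U&0\end{pmatrix}$$
for all $U,V\in M_2(\K)$. A vector $(x_1,x_2,x_3)$ in the kernel satisfies $x_1=Ux_3$, $x_2=Vx_3$ and
$(VU-UV)x_3=0$. So the matrix is invertible for $U=e_{12}$ and $V=e_{21}$, and Theorem \ref{t2} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}] For $k=\infty$ take $\cS=\{0\}$. For finite $k$ we use a classical
polynomial identity of matrix algebras. Consider, in two noncommuting variables,
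$$p(U,V)=\sum_{\tau}{\rm sgn}(\tau)\,U^{\tau(1)-1}V\,U^{\tau(2)-1}V\cdots U^{\tau(k)-1}V,$$
where $\tau$ runs over the permutations of $\{1,\dots,k\}$. This is an alternating multilinear expression
in $I,U,\dots,U^{k-1}$. By the Cayley--Hamilton theorem it vanishes on $M_n(\K)$ when $n<k$. When $n\geq k$,
take $U$ diagonal with distinct entries $\lambda_i$ and $V$ the cyclic shift, indices being read modulo $n$.
Then $p(U,V)$ sends the $i$-th basis vector to the $(i+k)$-th, multiplied up to sign by the Vandermonde
determinant of $\lambda_{i+1},\dots,\lambda_{i+k}$. So $p(U,V)$ is invertible.

We linearize $p$ by Higman's trick \cite{H}. A block matrix with an entry $a+bc$ is invertible if and only
if the matrix obtained by adding one row and one column, according to the pattern
$$a+bc\ \longmapsto\ \begin{pmatrix}a&b\\-c&I\end{pmatrix}$$
with the other new entries zero, is invertible. Repeating this step removes all monomials of degree at least
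$2$. We obtain $m$ and $L_0,L_1,L_2\in M_m(\K)$ such that, for all $n$ and all $U,V\in M_n(\K)$, the matrix
$L_0\otimes I_n+L_1\otimes U+L_2\otimes V$ is invertible exactly when $p(U,V)$ is.

Let $\cS$ be the span of $L_0,L_1,L_2$. The elements of $M_n(\cS)$ are the matrices
$L_0\otimes P+L_1\otimes U+L_2\otimes V$. If one of them is invertible, we may perturb $P$ to make it
invertible, and then multiply by $I_m\otimes P^{-1}$ to reduce to $P=I_n$. So $M_n(\cS)$ contains an
invertible matrix if and only if $n\geq k$, and Theorem \ref{t2} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}] Let $X$ be the real space of Theorem \ref{t1}. Its complexification
is $X^2$, with multiplication by $i$ given by $\mathsf J(x_1,x_2)=(-x_2,x_1)$, and it is a dual as a real
space. Suppose that it is $\C$-isomorphic to the dual of a complex space $V$. Taking real parts identifies
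$X^2$ with the real dual of $V$, and $\mathsf J$ with an adjoint operator. The weak$^*$ closed complement
$\cN=V^\perp$ of $X^2$ in its real bidual is then invariant under $\mathsf J^{**}$.

Denote also by $\mathsf J$ the same matrix acting on any square. By uniqueness in \eqref{graph}, $S_2$
commutes with $\mathsf J$, and by \eqref{TN} so does $T_\cN$. Therefore
$$\Psi(T_\cN)=\begin{pmatrix}s&-s'\\s'&s\end{pmatrix}$$
with $s,s'$ real skew-symmetric $3\times3$ matrices. Its determinant is $|\det(s+is')|^2=0$, since $s+is'$ is
skew-symmetric of odd size. This contradicts Proposition \ref{nec}.
\end{proof}

\section{The proof of the existence of symbols}\label{symbols}

It remains to prove Proposition \ref{main}. As in \cite{F}, the scalar symbols of Gowers and Maurey are
assembled into a matrix, and the position of the subspaces restricts the matrices which can occur. The
description of a space of linear maps by finitely many subspaces is a device of Brenner and Butler
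\cite{BB}. Subspaces of an exotic space were used by Kania and Laustsen \cite{KL} to force triangular
symbols.

\subsection{A lemma of linear algebra}

\begin{lemma}\label{la} Let $\Phi:H\to H$ be linear, with $\Phi(v)\in\cS v$ for all $v\in\cV$. Then there
is $s\in\cS$ such that $\Phi(h)=sh$ for all $h\in H$.
\end{lemma}

\begin{proof} Since $\Phi(e_{ij})\in\cS e_{ij}$, all columns of $\Phi(e_{ij})$ vanish except possibly the
$j$-th, which we call $c_{ij}$. For $j\geq2$, the first and the $j$-th columns of any matrix in
$\cS(e_{i1}+e_{ij})$ are equal, so $c_{ij}=c_{i1}$. Let $s$ be the matrix whose $i$-th column is $c_{i1}$.
Then $\Phi(e_{ij})=se_{ij}$ for all $i,j$, so $\Phi$ is left multiplication by $s$. Finally
$s=\Phi(I_m)\in\cS$.
\end{proof}

\subsection{Operators between powers of $A$ and $B$}

\begin{proof}[Proof of Proposition \ref{main}] Uniqueness and linearity are clear from the defining
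property. An operator from $A^n$ to $B^n$ is an $n\times n$ matrix of operators from $A$ to $B$, so it is
enough to treat $n=1$.

Let $T:A\to B$ and $h\in H$. For $y\in[g_t]_{t\in\Gamma_0}$ we have $h\otimes y\in A$. Apply Theorem
\ref{gm} to each of the $m^2$ coordinates of the operator $y\mapsto T(h\otimes y)$. This gives
$\Phi(h)\in H$ such that
$$\|T(h\otimes g_t)-\Phi(h)\otimes g_t\|\to0\qquad(t\to\infty,\ t\in\Gamma_0).$$
This relation determines $\Phi(h)$, so $\Phi$ is linear.

Let $v\in\cV$. Now $v\otimes y\in A$ for all $y$ in the larger space $[g_t]_{t\in\Gamma_0\cup\Gamma_v}$. By
Theorem \ref{gm} again, there is $h'\in H$ such that $T(v\otimes g_t)-h'\otimes g_t\to0$ along
$\Gamma_0\cup\Gamma_v$. Restricting to $\Gamma_0$ shows that $h'=\Phi(v)$. For $t\in\Gamma_v$, the $t$-th
coordinate of $T(v\otimes g_t)\in B$ lies in $\cS v\otimes g_t$. The coordinate projections of $C$ are
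contractive, so letting $t\to\infty$ in $\Gamma_v$ gives $\Phi(v)\in\cS v$. By Lemma \ref{la}, $\Phi$ is
left multiplication by an element $\Psi(T)$ of $\cS$.
\end{proof}

\section{Comments and problems}

The Gowers--Maurey space is what allows us to distinguish the powers of $X$. For Problems \ref{p1} and
\ref{p2} alone one can manage with less, since the first assertion of Proposition \ref{nec} depends only on
Section 3.

\begin{example} Let $A=C$ be Schlumprecht's space \cite{S}, and let $B=\{0\}$, so that $X=Y$. If $Y$ were a
dual then $\delta$ would be compact, which Proposition \ref{Y}(1) rules out. So $Y$ is complemented in the
separable space $Y^{**}$ and is not a dual.
\end{example}

In one respect our examples are as close to reflexivity as they can be. We recalled that a space complemented
in its bidual is a dual when $X^{**}/X$ is reflexive. Here $Q=X^{**}/X\simeq F_A\oplus B$ is not reflexive,
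but $Q^{**}/Q\simeq A$ is.

The set of integers $n$ for which $X^n$ is a dual is closed under addition, and Theorem \ref{t3} realizes all
final segments of $\N$ other than $\N$ itself, which reflexive spaces realize.

\begin{quest} Does every additive subsemigroup of $\N$ arise in this way? In particular, is there a separable
space whose $n$-th power is a dual exactly when $n$ is even?
\end{quest}

We have made no attempt to optimize the norm of the projection from $X^{**}$ onto $X$.

\begin{quest} Must a contractively complemented subspace of a separable space $V^*$ be a dual?
\end{quest}

\end{document}
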